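\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thm2}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{sett}[thm]{Setting}
\numberwithin{equation}{section}

\newcommand{\sD}{\mathsf{D}}\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}\newcommand{\sW}{\mathsf{W}}
\newcommand{\sX}{\mathsf{X}}\newcommand{\sY}{\mathsf{Y}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fl}{\mathfrak{l}}
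\newcommand{\fm}{\mathfrak{m}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbb{A}}\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}\newcommand{\bq}{\mathbf{q}}
\newcommand{\bF}{\breve{F}}\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\Qla}{\overline{\mathbb{Q}}_\ell}
\newcommand{\IC}{\mathrm{IC}}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\La}{La}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\cInd}{cInd}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\pr}{pr}

\title[Deligne--Lusztig induction for arbitrary parabolic subgroups]{Positive-depth Deligne--Lusztig induction for arbitrary parabolic subgroups}
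\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the positive-depth parahoric Deligne--Lusztig induction of a generic character for every parabolic subgroup, in every residual characteristic, and with rational, integral or modular coefficients. It is concentrated in the middle degree, where it equals the induction step of twisted Yu's construction, and it is the same with and without supports. This removes the convexity and anisotropy hypotheses from a theorem of Takaya and answers his question on supports. For Howe-factorizable characters of elliptic tori, we need convexity only inside the first twisted Levi subgroup. An example with a regular character shows that this last hypothesis cannot be dropped.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Background}

Positive-depth Deligne--Lusztig varieties (\cite{Lus04}, \cite{CI21}) give a geometric counterpart of Yu's construction \cite{Yu01}, in the twisted form of \cite{FKS23}. Their definition involves a parabolic subgroup over the maximal unramified extension. For virtual characters induced from tori, the dependence on this choice and the comparison with Yu's construction are studied in \cite{Cha24}, \cite{Nie24}, \cite{CO25} and \cite{LN25}, under conditions on the residue field.

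The general results on individual cohomology groups require the parabolic subgroup to be \emph{convex}, a combinatorial condition due to Ivanov and Nie. For convex Borel subgroups they treat Howe-factorizable characters of elliptic tori \cite{IN25}, and Liu, Nie and Yu have recently treated all characters \cite{LNY26}. For convex parabolic subgroups, Takaya \cite{Tak26} treats generic characters of twisted Levi subgroups and identifies the cohomology with twisted Yu's construction over every residue field.

In depth zero, no such condition appears in the theorems of Bonnaf\'e--Rouquier on supports \cite[Th\'eor\`eme 11.7]{BR03} and of Bonnaf\'e--Dat--Rouquier on changing the parabolic subgroup \cite[Theorem 7.2]{BDR17}. We prove positive-depth versions of these theorems. In particular, convexity plays no role for generic characters. We also show that it cannot be dispensed with for all regular characters of tori.

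\subsection{The generic case}

Let $G$ be a connected reductive group over a non-archimedean local field $F$ with residue field $k$. Let $M\subset G$ be a twisted Levi subgroup that splits over $\bF$, and let $x$ be a point of its building. A parabolic subgroup $P\subset G_{\bF}$ with Levi factor $M_{\bF}$ defines a smooth variety $\sY_{P,r}$ with commuting actions of $\sG_r(k)=G(F)_x/G(F)_{x,r+}$ and $\sM_r(k)$. On the algebraic side, a $(G,M)$-generic character $\phi$ of depth $r$ defines the induction step
\[
\Ind_{r,\phi}(\rho)=\cInd_{M(F)_xG(F)_{x,r/2}}^{G(F)_x}\bigl(\kappa\otimes(\rho\otimes\phi)\bigr)
\]
of twisted Yu's construction, where $\kappa$ is the twisted Heisenberg--Weil representation. The coefficient ring $\Lambda$ may be rational, integral or modular (see Notation).

\begin{thm2}[Corollary \ref{cor:generic}]\label{thmA}
For every $P$ and every representation $\rho$ of $M(F)_x/M(F)_{x,r}$, the map that forgets supports is an isomorphism
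\[
R\Gamma_c(\sY_{P,r},\IC)\otimes_{\sM_r(k)}(\rho\otimes\phi)\xrightarrow{\ \sim\ }R\Gamma(\sY_{P,r},\IC)\otimes_{\sM_r(k)}(\rho\otimes\phi),
\]
and both sides are isomorphic to $\Ind_{r,\phi}(\rho)$, placed in degree $0$.
\end{thm2}

Takaya \cite[Theorem 7]{Tak26} computes the left-hand side when $P$ is convex, $Z_M/Z_G$ is anisotropic and $\Lambda=\Qla$. The assertion on supports is asked in \cite[Remark 6.24]{Tak26} and is left open there even for convex $P$. Takaya deduces from his formula the Euler characteristic conjecture of Chan and Oi \cite[Conjecture 5.12]{CO25} for convex $P$; Theorem \ref{thmA} gives it for all $P$. Yu's condition \textbf{GE2} is not needed. The one result of \cite{Tak26} that we use is the identification of $\kappa$ in the cohomology of a Heisenberg variety (Theorem \ref{thm:Takaya}).

The same method compares two parabolic subgroups under a condition only on the roots that separate them. Let $L$ be a twisted Levi subgroup that splits over $\bF$, and let $X$ be an $L$-invariant linear form in depth $r$. It defines a central idempotent $e_X$ of $\Lambda[\sL_r(k)]$.

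\begin{thm2}[Theorem \ref{thm:independence}]\label{thmB}
Let $Q$ and $Q'$ be parabolic subgroups with Levi factor $L_{\bF}$. If $X(\bar H_\alpha)\neq0$ for every root $\alpha$ of $Q$ that is not a root of $Q'$, then
\[
R\Gamma_c(\sY_{Q,r},\IC)e_X\cong R\Gamma_c(\sY_{Q',r},\IC)e_X
\]
in the derived category of $(\sG_r(k),\sL_r(k))$-bimodules.
\end{thm2}

When $L$ is a torus, this applies to any character, with or without a Howe factorization.

For the proofs, we attach a unipotent subgroup $V_\mu\subset\sG_r$ to each real cocharacter $\mu$ of $Z_L$. For large $\mu$ it is the unipotent radical of a parabolic subgroup. For small $\mu$ it is a subgroup of the kind used by Chen--Stasinski \cite{CS17} and Nie \cite{Nie24}. When $\mu$ crosses a wall, $V_\mu$ loses one Lagrangian of a Heisenberg subquotient and gains the opposite one. A Fourier transform shows that the cohomology, with or without supports, does not change.

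This step is a geometric form of root exchange \cite{GRS11}. It combines the cyclic shift of \cite[Theorem 1.6]{DL76} and \cite{BDR17} with the intertwining of Lagrangian models in \cite{GH09} and \cite{LL09}. For character sheaves on $\sG_r$, the good behavior of generic parabolic induction is due to Bezrukavnikov and Chan \cite{BC24}.

\subsection{Application to Howe-factorizable characters}

Let $T$ be a maximal torus that splits over $\bF$. Let $\theta=\theta_0\phi_1\cdots\phi_n$ be a character of $T(F)$ with a Howe factorization \cite{Kal19} along $G=G_1\supset G_2\supset\dots\supset G_{n+1}\supset T$, of depths $r_1>\dots>r_n$ (see Setting \ref{sett:Howe}). For a Borel subgroup $B\supset T_{\bF}$, put $\cR^G_{B,r}(\theta)=R\Gamma_c(\sY_{B,r},\IC)\otimes_{\sT_r(k)}\theta$.

\begin{thm2}[Theorem \ref{thm:Howe}]\label{thmC}
For every $B$, there are an explicit $\delta\geq0$ and a decomposition
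\[
\cR^G_{B,r_1}(\theta)\cong\Ind_{r_1,\phi_1}\circ\dots\circ\Ind_{r_n,\phi_n}\bigl(\cR^{G_{n+1}}_{B\cap G_{n+1},0}(\theta_0)\bigr)[-\delta]\oplus\cE.
\]
If $T$ is elliptic in $G_2$ and $B\cap G_2$ is convex, then $\cE=0$.
\end{thm2}

The corresponding formula in \cite[Theorem 1.1]{IN25} assumes that $T$ is elliptic in $G$, that $B$ is convex in $G$, and that $G_{n+1}$ is a standard Levi subgroup for $B$. In view of Theorem \ref{thmA}, one might expect that $\cE=0$ for every $B$, at least when $T$ is elliptic and $\theta$ is regular. This is false.

\begin{thm2}[Theorem \ref{thm:example}]\label{thmD}
Let $F=k(\!(\pi)\!)$, $G=\GL_{48}$ and $\Lambda=\Qla$. There are an elliptic unramified torus $T$, a regular character $\theta$ of depth $1$ and a Borel subgroup $B$ such that $\cE$ has nonzero cohomology in two consecutive degrees. In particular, $\cR^G_{B,1}(\theta)$ is not concentrated in one degree.
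\end{thm2}

The example also shows that the level-lowering identity of virtual representations in \cite[Theorem 2]{Cha24} does not hold degree by degree for every $B$. The summand that we exhibit has Euler characteristic zero, and none of our proofs uses that identity. We do not determine $\cE$ in general.

\subsection*{The structure of the paper}

Section \ref{sec:exchange} proves the exchange step for an abstract algebraic group. Section \ref{sec:walls} constructs the groups $V_\mu$ and proves Theorem \ref{thmB}. Section \ref{sec:Yu} reduces the cohomology to a Heisenberg group and proves Theorem \ref{thmA}. Section \ref{sec:Howe} studies the change of level and proves Theorem \ref{thmC}. Section \ref{sec:example} contains the example.

\subsection*{Notation}

The field $k$ has $q$ elements and characteristic $p$, $\pi$ is a uniformizer of $F$, and $\bF$ is the completed maximal unramified extension, with Frobenius $\sigma$. Fix a prime $\ell\neq p$. The ring $\Lambda$ is $\Qla$, or the ring of integers or the residue field of a finite extension of $\mathbb{Q}_\ell(\mu_p)$. Fix a nontrivial character $\psi\colon k\to\Lambda^\times$, and write $\cL_\psi(f)$ for the Artin--Schreier sheaf of a function $f$.

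Varieties are perfect schemes over $\bar k$ whose connected components are perfectly of finite type. In particular, Frobenius is invertible. Smooth means perfectly smooth. If there are infinitely many connected components, $R\Gamma$ denotes the direct sum over them. Direct images and tensor products are derived, and Tate twists are omitted. On a smooth variety of pure dimension $d$, we put $\IC=\Lambda[d]$.

\section{Exchange of polarizations}\label{sec:exchange}

In this section, we compare the Deligne--Lusztig varieties of two unipotent subgroups that differ by a pair of opposite Lagrangians.

\subsection{Deligne--Lusztig varieties of unipotent subgroups}

Let $\sK$ be a perfect group scheme over $k$ such that $\sK^\circ$ is the perfection of a linear algebraic group and $\sK=\sK^\circ\sK(k)$. The Lang map $\La(h)=\sigma(h)h^{-1}$ is a $\sK(k)$-torsor over $\sK^\circ$.

\begin{defi}
For a connected unipotent closed subgroup $V\subset\sK_{\bar k}$, let
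\[
\sX(V)=\La^{-1}(V),\qquad \sY(V)=\{Vh\in V\backslash\sK\mid\La(h)\in\sigma(V)V\}.
\]
\end{defi}

Since $\La(vh)=\sigma(v)\La(h)v^{-1}$, the map $\sX(V)\to\sY(V)$ is a torsor under $V\cap\sigma^{-1}(V)$. So $\sY(V)$ is smooth of dimension $\dim V-\dim(V\cap\sigma(V))$.

Fix a vector subgroup $Z\subset\sK$ and a linear form $X\colon Z\to\Ga$, both defined over $k$. Fix also a subgroup $\Gamma\subset\sK(k)$ that contains $Z(k)$, normalizes $Z$ and fixes $X$. The character $\psi\circ X$ of $Z(k)$ gives a central idempotent $e_X\in\Lambda[\Gamma]$. If $\Gamma$ normalizes $V$, pullback along $h\mapsto hg$ and $h\mapsto\gamma h$ makes the cohomology of $\sY(V)$ a $(\sK(k),\Gamma)$-bimodule.

\begin{defi}
For smooth varieties $Y,Y'$ of pure dimension with such actions, we write $Y\sim Y'$ if the arrow $R\Gamma_c(Y,\IC)e_X\to R\Gamma(Y,\IC)e_X$ is isomorphic to the corresponding arrow for $Y'$, in the derived category of bimodules.
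\end{defi}

\subsection{Adjacent subgroups}

\begin{defi}\label{defi:adjacent}
Let $V_1,V_2$ be connected unipotent closed subgroups of $\sK_{\bar k}$, and put $V_0=V_1\cap V_2$ and $H=V_1ZV_2$. We call $V_1$ and $V_2$ \emph{adjacent} if the following hold.
\begin{enumerate}
\item $H$ is a closed subgroup and $V_0$ is connected and normal in $H$. The quotients $\fa=V_1/V_0$ and $\fb=V_2/V_0$ are vector groups, $Z$ is central in $H/V_0$, and multiplication $\fa\times Z\times\fb\to H/V_0$ is an isomorphism of varieties.
\item For $a\in\fa$ and $b\in\fb$, the commutator $\langle a,b\rangle=aba^{-1}b^{-1}$ lies in $Z$, and $X\langle a,b\rangle$ is a perfect bilinear pairing.
\item For $W=\sigma(V_1)$ and for $W=\sigma^{-1}(V_2)$, the group $(W\cap H)V_0$ equals $V_1$ or $V_2$.
\end{enumerate}
\end{defi}

We use the following case of the equality of the two Fourier transforms \cite[Th\'eor\`eme 2.4.1]{KL85}. For the projection $\pr\colon\fa\times\fb\to\fb$ and a perfect pairing $f$, the map
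\begin{equation}\label{eq:Fourier}
\pr_!\cL_\psi(f)\longrightarrow\pr_*\cL_\psi(f)
\end{equation}
is an isomorphism, and both sides are supported at $0$.

\begin{prop}\label{prop:exchange}
If $V_1$ and $V_2$ are adjacent and normalized by $\Gamma$, then $\sY(V_1)\sim\sY(V_2)$.
\end{prop}

\begin{proof}
Consider the subvariety of $V_0\backslash\sK$ given by
\[
C=\{V_0h\mid\sigma(h)h^{-1}\in\sigma(V_1)V_2\}=\{V_0h\mid\sigma^{-1}(h)h^{-1}\in\sigma^{-1}(V_2)V_1\}.
\]
We show $C\sim\sY(V_1)$. The varieties $\sY(V_i)$ do not change when $\sigma$ is replaced by $\sigma^{-1}$, and the Lang maps for $\sigma^{-1}$ are also \'etale torsors. So the same argument, applied to $(\sigma^{-1},V_2,V_1)$ in place of $(\sigma,V_1,V_2)$, gives $C\sim\sY(V_2)$. Put $W=\sigma(V_1)$. All the maps below are equivariant under $\sK(k)\times\Gamma$, apart from those in one local verification.

First, suppose $(W\cap H)V_0=V_2$. Then $WV_2=WV_0$ and $W\cap V_1\subset V_0$. Hence $wv\mapsto V_0v$ is a well-defined morphism $WV_1\to\fa$ with zero locus $WV_2$. Its value at $\La(vh)$, for $v\in V_1$, is its value at $\La(h)$ minus the class of $v$. Thus $C$ is a section over $\sY(V_1)$ of the $\fa$-torsor $V_0\backslash\sK\to V_1\backslash\sK$. So $C\cong\sY(V_1)$.

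Next, suppose $(W\cap H)V_0=V_1$. Then $W\cap H\subset V_1$, so $wy\mapsto V_1y$ defines a morphism
\[
(\zeta,\beta)\colon WH\longrightarrow V_1\backslash H\cong Z\times\fb.
\]
Since $WV_1=WV_0$, we have $WV_2=WV_1V_2=\{\zeta=0\}$ and $WV_1=\{\zeta=0,\ \beta=0\}$. Let $\widehat S=\La^{-1}(WH)$, and regard $\zeta$ and $\beta$ as functions on $\widehat S$ through $\La$. The group $Z$ normalizes $V_1$ and $W$. So for $z\in Z$ and $v\in V_1$ with class $a\in\fa$, we have
\begin{equation}\label{eq:cocycle}
\beta(zvh)=\beta(h),\qquad\zeta(zvh)=\zeta(h)+\sigma(z)-z+\langle a,\beta(h)\rangle.
\end{equation}
Put $E=ZV_0\backslash\widehat S$ and $S=ZV_1\backslash\widehat S$. The projection $\varpi\colon E\to S$ is an $\fa$-torsor, and $\beta$ descends to $S$. Let $i\colon S_0\hookrightarrow S$ be its zero locus. By \eqref{eq:cocycle}, the maps $C\to E$ and $\sY(V_1)\to S_0$ are $Z(k)$-torsors, and over $\varpi^{-1}(S_0)$ the first is the pullback of the second. Let $\cF$ and $\cF_0$ be the rank one local systems on $E$ and $S_0$ that $e_X$ cuts out of these torsors.

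We claim that $\varpi_!\cF\to\varpi_*\cF$ is an isomorphism of complexes supported on $S_0$. This can be checked after the smooth surjective base change $\widehat S\to S$. There $E$ becomes $\widehat S\times\fa$. By \eqref{eq:cocycle}, $\cF$ becomes the tensor product of $\cL_\psi(\pm X\langle a,\beta(h)\rangle)$ with a local system pulled back from $\widehat S$. A section of $V_2\to\fb$ identifies $WH$ with $WZV_1\times\fb$, and $\beta$ with the second projection. As $\La$ is \'etale, $\beta\colon\widehat S\to\fb$ is smooth. The claim now follows from \eqref{eq:Fourier} by smooth and proper base change.

Let $d=\dim\fa=\dim\fb$. By the claim and the trace map over $S_0$,
\[
\varpi_*\cF\cong\varpi_!\cF\cong i_*\cF_0[-2d].
\]
Therefore the arrow $R\Gamma_c(E,\cF)\to R\Gamma(E,\cF)$ is isomorphic to the shift by $[-2d]$ of $R\Gamma_c(S_0,\cF_0)\to R\Gamma(S_0,\cF_0)$. Finally, $\dim C=\dim S+d=\dim\sY(V_1)+2d$, so the shift is absorbed by the normalization of $\IC$.
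\end{proof}

\section{Wall crossing in parahoric group schemes}\label{sec:walls}

In this section, we join unipotent radicals of parabolic subgroups by chains of adjacent subgroups.

\subsection{Preliminaries}

\begin{sett}
Let $L\subset M\subset G$ be twisted Levi subgroups that split over $\bF$, and let $x$ be a point of the enlarged building of $L$. Choose a maximal torus $T\subset L$ over $F$ that splits over $\bF$ and whose apartment contains $x$. Its root systems are $\Phi_L\subset\Phi_M\subset\Phi$.
\end{sett}

Let $G(F)_x$ be the stabilizer of $x$ in the reduced building of $G$. The proofs work equally for any subgroup of it that contains $G(F)_{x,0}$. Put $M(F)_x=M(F)\cap G(F)_x$, and likewise for $L$ and $T$. If $Z_M/Z_G$ is anisotropic, this is the stabilizer in the reduced building of $M$, as in \cite{Tak26}.

For $r\geq0$, let $\sG_r$ be the perfect group scheme generated by $\sG_r^\circ=G(\bF)_{x,0}/G(\bF)_{x,r+}$ and $\sG_r(k)=G(F)_x/G(F)_{x,r+}$. For $r>0$, let $\fg_r$ be the vector group $G(\bF)_{x,r}/G(\bF)_{x,r+}$. We use the same notation for $M$, $L$ and $T$. Let $Q\subset G_{\bF}$ be a parabolic subgroup with Levi factor $L_{\bF}$ and unipotent radical $U$, and let $\sU=\sU_r\subset\sG_r$ be the image of $U(\bF)\cap G(\bF)_{x,0}$. We put
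\[
\sX_{Q,r}=\sX(\sU),\qquad\sY_{Q,r}=\sY(\sU)=(\sU\cap\sigma^{-1}(\sU))\backslash\sX_{Q,r},
\]
and add a superscript $G$ when necessary. For $L=M$, this is the variety of \cite[Section 6]{Tak26}.

Until the end of Section \ref{sec:Yu}, $r$ is a positive integer. Let $\bar H_\alpha\in\ft_r$ be the class of $\pi^r\,d\alpha^\vee(1)$. Fix $X\in(\Lie^*(L)^L)(F)$ lying in $\Lie^*(L)_{x,-r}$. It induces a linear form on $\fl_r$ that is fixed by $\sL_r$ and vanishes on the root spaces. We apply Section \ref{sec:exchange} with
\[
\sK=\sG_r,\qquad Z=\fl_r,\qquad\Gamma=\sL_r(k).
\]

\begin{defi}[cf.\ {\cite[Definition 3.1]{Tak26}}]
An element $X$ of $(\Lie^*(M)^M)(F)\cap\Lie^*(M)_{x,-r}$ is \emph{$(G,M)$-generic of depth $r$} if it is nonzero on $\fm_r$ and $X(\bar H_\alpha)\neq0$ for all $\alpha\in\Phi\setminus\Phi_M$. A character $\phi$ of $M(F)$ is \emph{$(G,M)$-generic of depth $r$} if it is trivial on $M(F)_{x,r+}$ and equals $\psi\circ X$ on $\fm_r(k)$ for such an $X$.
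\end{defi}

These are Yu's conditions \textbf{GE0} and \textbf{GE1}. They force the depth to be an integer, because $M$ splits over $\bF$.

Let $\tPhi$ be the set of pairs $a=(\alpha,s)$ with $\alpha\in\Phi$, $0\leq s\leq r$ and $U_{\alpha,x,s}\neq U_{\alpha,x,s+}$. Let $U_a\subset\sG_r$ be the image of $U_{\alpha,x,s}$; it is trivial if $s>r$. The map $a\mapsto a^*=(-\alpha,r-s)$ is an involution of $\tPhi$. We recall two standard facts.
\begin{enumerate}
\item[(F1)] Let $a=(\alpha,s)$ and $b=(\beta,t)$. If $\alpha+\beta\neq0$, then $[U_a,U_b]$ lies in the group generated by the $U_{ia+jb}$ with $i,j\geq1$. If $\alpha+\beta=0$ and $s+t>r$, then $U_a$ and $U_b$ commute. If $b=a^*$, the commutator of elements with leading coefficients $y,y'\in\bar k$ is $c_ayy'\bar H_\alpha$ with $c_a\neq0$, up to factors in $U_{(\alpha,s+1)}$ and $U_{(\beta,t+1)}$.
\item[(F2)] Suppose that $\Psi\subset\tPhi$ is stable under sums and under $(\alpha,s)\mapsto(\alpha,s+1)$ whenever the result lies in $\tPhi$. Suppose also that $s+t\geq r$ whenever $(\alpha,s),(-\alpha,t)\in\Psi$. Then $\Psi$ comes from a concave function that is positive at $0$. So the group generated by $\ft_r$ and the $U_a$, $a\in\Psi$, is the product, as a variety and in any order, of $\ft_r$ and the largest such $U_a$ for each root \cite[Proposition 7.3.12]{KP23}. If always $s+t>r$, the factor $\ft_r$ may be omitted. Intersections of such groups are computed factor by factor.
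\end{enumerate}

\subsection{Subgroups attached to cocharacters}

Fix a parabolic subgroup of $M_{\bF}$ with Levi factor $L_{\bF}$, and let $\Phi_M^+$ be the set of roots of its unipotent radical. Consider the open convex cone
\[
\cC=\{\mu\in X_*(Z_L^\circ)\otimes\mathbb{R}\mid\langle\alpha,\mu\rangle>0\text{ for all }\alpha\in\Phi_M^+\}.
\]
For $a=(\alpha,s)$, put $a(\mu)=s+\langle\alpha,\mu\rangle$.

\begin{defi}
For $\mu\in\cC$, let $V_\mu\subset\sG_r$ be generated by the $U_a$ with $a$ in
\[
\Psi_\mu=\{(\alpha,s)\in\tPhi\mid\alpha\in\Phi_M^+\}\cup\{a=(\alpha,s)\in\tPhi\mid\alpha\notin\Phi_M,\ a(\mu)>r/2\}.
\]
Define $\overline\Psi_\mu$ in the same way with $\geq$ in place of $>$. A \emph{wall} is a hyperplane $a(\mu)=r/2$, where $a=(\alpha,s)\in\tPhi$ and $\alpha\notin\Phi_M$. We call $\mu$ \emph{regular} if it lies on no wall.
\end{defi}

\begin{lem}\label{lem:sums}
Let $a,b\in\overline\Psi_\mu$ and $i,j\geq1$. Suppose that $c=ia+jb=(\gamma,u)$ satisfies $\gamma\in\Phi\cup\{0\}$ and $u\leq r$. Then either $c\in\Psi_\mu$, or
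\[
a,b\notin\Psi_\mu,\qquad i=j=1,\qquad u=r,\qquad\gamma\in\Phi_L\cup\{0\}.
\]
\end{lem}

\begin{proof}
Let $\alpha,\beta$ be the roots underlying $a,b$. Note that $a(\mu),b(\mu)>0$. If both roots lie in $\Phi_M$, then $\gamma\in\Phi_M^+$. If exactly one does, then $\gamma\notin\Phi_M\cup\{0\}$ and $c(\mu)>r/2$. If neither does, then $c(\mu)\geq r$, which settles the case $\gamma\notin\Phi_M\cup\{0\}$. In the remaining case, $\langle\gamma,\mu\rangle=c(\mu)-u\geq0$. If this number is positive, then $\gamma\in\Phi_M^+$. If it is zero, then $\gamma\in\Phi_L\cup\{0\}$ and all the inequalities used are equalities.
\end{proof}

\begin{lem}\label{lem:Vmu}
The group $V_\mu$ is connected, unipotent, of the form described in \textup{(F2)} without the factor $\ft_r$, and normalized by $\sL_r$.
\end{lem}

\begin{proof}
Lemma \ref{lem:sums} shows that (F2) applies to $\Psi_\mu$. If $a\in\Psi_\mu$ and $b=(\beta,t)\in\tPhi$ with $\beta\in\Phi_L$, then every $ia+jb\in\tPhi$ lies in $\Psi_\mu$. So the root groups of $\sL_r$ normalize $V_\mu$. Together with elements that normalize $T$ and fix $x$, they generate $\sL_r$. The latter elements preserve $\Psi_\mu$, since membership in $\Psi_\mu$ depends only on $s$ and $\alpha|_{Z_L^\circ}$.
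\end{proof}

\begin{prop}\label{prop:wall}
Let $\mu_1,\mu_2\in\cC$ be regular and separated by exactly one wall. Suppose that $X(\bar H_\alpha)\neq0$ for every $(\alpha,s)$ defining this wall. Then $V_{\mu_1}$ and $V_{\mu_2}$ are adjacent, so $\sY(V_{\mu_1})\sim\sY(V_{\mu_2})$.
\end{prop}

\begin{proof}
Let $\mu_0$ be the point where the segment $[\mu_1,\mu_2]$ meets the wall. Then
\[
\Psi_{\mu_i}=\Psi_{\mu_0}\sqcup\cA_i,\qquad\overline\Psi_{\mu_0}=\Psi_{\mu_0}\sqcup\cA_1\sqcup\cA_2,\qquad\cA_2=\cA_1^*,
\]
where $\cA_1\sqcup\cA_2$ is the set of elements that define the wall. Thus $V_0=V_{\mu_0}$.

Let $a\in\overline\Psi_{\mu_0}$ and $b=(\beta,r)$ with $\beta\in\Phi_L\cup\{0\}$. Any $ia+jb\in\tPhi$ has value greater than $r$ at $\mu_0$ and lies in $\Psi_{\mu_0}$. Together with Lemma \ref{lem:sums}, this shows that (F2) applies to $\overline\Psi_{\mu_0}\cup\{(\beta,r)\mid\beta\in\Phi_L\}$. The resulting group is $H$. By (F1), $V_0$ is normal in $H$, the group $Z$ is central modulo $V_0$, and all commutators lie in $Z$ modulo $V_0$. The roots occurring in one $\cA_i$ have positively proportional restrictions to $Z_L^\circ$, so no sum of two of them lies in $\Phi_L\cup\{0\}$. Hence $V_{\mu_i}/V_0$ is a vector group with one coordinate for each element of $\cA_i$. This proves condition (1) of Definition \ref{defi:adjacent}.

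Since $X$ vanishes on the root spaces of $\fl_r$, (F1) gives
\[
X\langle y,y'\rangle=\sum_{a=(\alpha,s)\in\cA_1}c_aX(\bar H_\alpha)\,y_ay'_{a^*}.
\]
This proves condition (2).

Finally, let $W=\sigma^{\pm1}(V_{\mu_i})$. It has no factor in $\ft_r$ or in a root group of $L$. For $\alpha\notin\Phi_M$, it contains $U_a$ if and only if $a(\sigma^{\pm1}\mu_i)>r/2$. The set of walls is $\sigma$-stable, so $\sigma^{\pm1}\mu_i$ lies strictly on one side of our wall. Therefore $W$ involves all of one of $\cA_1,\cA_2$ and none of the other. Condition (3) follows from (F2), and Proposition \ref{prop:exchange} applies.
\end{proof}

\subsection{Change of the parabolic subgroup}

Suppose that $Q\cap M$ is the parabolic subgroup used to define $\cC$. If $\langle\alpha,\mu\rangle>r/2$ for all roots $\alpha$ of $U$, then $\mu\in\cC$ is regular and
\begin{equation}\label{eq:deep}
V_\mu=\sU.
\end{equation}

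\begin{thm}\label{thm:independence}
Let $Q,Q'$ be parabolic subgroups with Levi factor $L_{\bF}$. If $X(\bar H_\alpha)\neq0$ for every root $\alpha$ of $Q$ that is not a root of $Q'$, then $\sY_{Q,r}\sim\sY_{Q',r}$.
\end{thm}

\begin{proof}
Take $M=L$, so that $\cC$ is the whole space. Choose $\mu$ and $\mu'$ as in \eqref{eq:deep} for $Q$ and $Q'$, such that the segment between them meets the walls one at a time. If it meets the wall of $(\alpha,s)$, then exactly one of $Q$ and $Q'$ has $\alpha$ as a root, and so $X(\bar H_\alpha)\neq0$. Apply Proposition \ref{prop:wall} at each wall.
\end{proof}

\section{Comparison with twisted Yu's construction}\label{sec:Yu}

In this section, $\phi$ is a $(G,M)$-generic character of depth $r$, given on $\fm_r(k)$ by $\psi\circ X$. We use the restriction of $X$ to $\Lie(L)$ to define $e_X$. For a complex $K$ with a left action of $\fm_r(k)$, we write $K=\bigoplus_\xi K_\xi$ for its decomposition by the characters of this finite $p$-group.

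\subsection{The Heisenberg variety}

Let $G(\bF)_{x,r,r/2}$ be Yu's group, generated by $M(\bF)_{x,r}$ and the $U_{\alpha,x,r/2}$ for $\alpha\notin\Phi_M$. Let $\sD\subset\sG_r$ be generated by the $U_{(\alpha,s)}$ with $\alpha\notin\Phi_M$ and $s>r/2$. The quotient $\sH$ of the image of $G(\bF)_{x,r,r/2}$ by $\sD$ is a central extension by $\fm_r$ of a vector group. The latter has one coordinate for each root in
\[
R=\{\alpha\in\Phi\setminus\Phi_M\mid(\alpha,r/2)\in\tPhi\}.
\]
Fix once and for all an auxiliary parabolic subgroup $P_0=M_{\bF}N$. The image $\fn\subset\sH$ of $N(\bF)_{x,r/2}$ is commutative and normalized by $\sM_r$. Let $\sY^{\sH}=\sY(\fn)$, formed in $\sH$. The group $\sH(k)\rtimes M(F)_x$ acts on it by right translation and conjugation.

Put $\bar\sH=\sH/\Ker X$, an extension with center $\Ga$. The quotient of $\sY^{\sH}$ by $(\Ker X)(k)$ is the variety $\sY(\fn)$ formed in $\bar\sH$. So the $\phi$-part of the cohomology of $\sY^{\sH}$ can be computed in $\bar\sH$.

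\begin{prop}\label{prop:Heisenberg}
The map $R\Gamma_c(\sY^{\sH},\IC)_\phi\to R\Gamma(\sY^{\sH},\IC)_\phi$ is an isomorphism. Both sides are free $\Lambda$-modules of rank $q^{|R|/2}$, placed in degree $0$.
\end{prop}

\begin{proof}
We work in $\bar\sH$ and forget the action of $M(F)_x$. Here the root groups of $\alpha,\beta\in R$ commute unless $\beta=-\alpha$, in which case they pair perfectly. So any decomposition $R=R^+\sqcup-R^+$ defines a commutative subgroup, and two decompositions that differ in one pair of roots define adjacent subgroups, with $Z=\Ga$. By Proposition \ref{prop:exchange}, we may replace $\fn$ by the subgroup of any $R^+$. The group $\bar\sH$ is the central product of the groups attached to the orbits of $\langle\sigma,-1\rangle$ in $R$. By the K\"unneth formula, we may assume that $R$ is the orbit of one root $\alpha$.

If $-\alpha$ is not a Frobenius conjugate of $\alpha$, take the Frobenius orbit of $\alpha$ as $R^+$. Then $\sY(\fn)=\fn(k)\backslash\bar\sH(k)$ is finite, and the claim is clear.

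Otherwise $|R|=2d$, and we take $R^+=\{\sigma^i(\alpha)\mid0\leq i<d\}$. A point of $\fn\backslash\bar\sH$ has a central coordinate $z$ and coordinates $y_i$ in the root groups of $\sigma^i(\alpha)$ for $d\leq i<2d$. The set $\sigma(\fn)\fn$ involves only the indices $0\leq i\leq d$. So the equations of $\sY(\fn)$ say, up to nonzero constants, that $y_{i+1}=y_i^q$ for $d\leq i<2d-1$ and that $z^q-z=y_dy_{2d-1}^q$. We are reduced to the sheaf $\cL_\psi(cy^{q^d+1})$ on $\bA^1$, with $c\neq0$. It is wildly ramified at infinity, with Swan conductor $q^d+1$. Hence its cohomology is the same with and without supports and lies in degree $1$, also modulo $\ell$. Its rank is $q^d$ by the Grothendieck--Ogg--Shafarevich formula.
\end{proof}

We denote this representation of $\sH(k)\rtimes M(F)_x$ by $\kappa$. Its formation commutes with change of coefficients. To identify it, let $\fn_0\subset\fn$ be the sum of the root groups whose whole Frobenius orbit lies in $\fn$, and let $\fn_1$ be the sum of the root groups of $\fn$ that do not lie in $\sigma(\fn)$.

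\begin{thm}[{\cite[Theorems 3 and 6]{Tak26}}]\label{thm:Takaya}
Let $\Lambda=\Qla$ and $\sW=\{h\in\bar\sH\mid\La(h)\in\fn_0\oplus\fn_1\}$. The $\psi$-isotypic part of $H^*_c(\sW,\Qla)$ lies in a single degree. As a representation of $\bar\sH(k)\rtimes M(F)_x$, it is the twisted Heisenberg--Weil representation $\kappa_{x,r,\phi}$.
\end{thm}

For $p\neq2$, Takaya shows that $\kappa_{x,r,\phi}$ is Yu's Heisenberg--Weil representation twisted by the character of \cite{FKS23}.

Write $\fn=\fn_0\oplus\fn'$, where $\fn'$ is the sum of the remaining root groups. No Frobenius orbit stays in $\fn'$, so the map $(a,v)\mapsto a+\sigma(v)-v$ is an isomorphism $\fn_1\times(\fn'\cap\sigma^{-1}(\fn'))\to\fn'$. Hence $\sW\cong(\fn'\cap\sigma^{-1}(\fn'))\backslash\sX(\fn)$, which is an equivariant $\fn_0$-torsor over $\sY(\fn)$. It follows that $\kappa=\kappa_{x,r,\phi}$ when $\Lambda=\Qla$. For the other coefficient rings, $\kappa$ is a lattice in $\kappa_{x,r,\phi}$ or its reduction.

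\begin{defi}[cf.\ {\cite[Definition 3.3]{Tak26}}]
Let $J=M(F)_xG(F)_{x,r,r/2}=M(F)_xG(F)_{x,r/2}$. For a complex $\rho$ of representations of $M(F)_x/M(F)_{x,r}$, put
\[
\Ind_{r,\phi}(\rho)=\cInd_J^{G(F)_x}\bigl(\kappa\otimes(\rho\otimes\phi)\bigr).
\]
Here $M(F)_x$ acts diagonally, and $G(F)_{x,r,r/2}$ acts only on $\kappa$.
\end{defi}

\subsection{Reduction to the twisted Levi subgroup}

\begin{thm}\label{thm:reduction}
Let $Q$ be any parabolic subgroup of $G_{\bF}$ with Levi factor $L_{\bF}$. There is an isomorphism of complexes of bimodules
\[
R\Gamma_c(\sY^G_{Q,r},\IC)e_X\cong\cInd_J^{G(F)_x}\bigoplus_\xi R\Gamma_c(\sY^{\sH},\IC)_\xi\otimes R\Gamma_c(\sY^M_{Q\cap M,r},\IC)_\xi\,e_X.
\]
Here $M(F)_x$ acts diagonally, $G(F)_{x,r,r/2}$ acts on the first factor and $\sL_r(k)$ on the second. The same holds for $R\Gamma$, compatibly with forgetting supports.
\end{thm}

\begin{proof}
Define $\cC$ by $Q\cap M$. By genericity, Proposition \ref{prop:wall} applies to every wall. Since $\cC$ is convex, \eqref{eq:deep} gives $\sY_{Q,r}\sim\sY(V_\mu)$ for every regular $\mu\in\cC$. Take $\mu=\varepsilon\lambda_0+\varepsilon^2\lambda$, where $\lambda_0\in X_*(Z_M^\circ)$ defines $P_0$, $\lambda\in\cC$, and $\varepsilon>0$ is small. Then $V_\mu$ is generated by $\sU_M=\sU\cap\sM_r$, the image of $N(\bF)_{x,r/2}$, and $\sD$.

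Let $\sJ\subset\sG_r$ be generated by $\sM_r$ and the image of $G(\bF)_{x,r,r/2}$. It is defined over $k$ and contains $V_\mu$. By Lang's theorem, $\sY(V_\mu)$ is induced from $\sJ(k)$ to $\sG_r(k)$ from the corresponding variety in $\sJ$. The subgroup $\sD\subset V_\mu$ is $\sigma$-stable and normal in $\sJ$. So the latter variety is $\sY'=\sY(\sU_M\fn)$, formed in
\[
\sJ/\sD=(\sM_r\ltimes\sH)/\fm_r.
\]
Multiplication $(m,h)\mapsto mh$ defines a torsor
\[
\sU_M\backslash\sM_r\times\fn\backslash\sH\longrightarrow\sU_M\fn\backslash(\sJ/\sD)
\]
under $\fm_r$, which acts by $(m,h)\mapsto(mz^{-1},zh)$. As $\sM_r$ normalizes $\fn$ and $\sigma(\fn)$, we have
\[
\La(mh)=\La(m)\cdot m\La(h)m^{-1},\qquad\sigma(\sU_M\fn)\,\sU_M\fn=\sigma(\sU_M)\sU_M\cdot\sigma(\fn)\fn.
\]
Over $\sY'$, therefore, $\La(h)$ lies in $\fm_r\sigma(\fn)\fn\cong\fm_r\times\sigma(\fn)\fn$. Its $\fm_r$-coordinate changes by $\sigma(z)-z$ under $z$, and the zero locus of this coordinate is $\sY^M_{Q\cap M,r}\times\sY^{\sH}$. Thus
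\[
\sY'\cong(\sY^M_{Q\cap M,r}\times\sY^{\sH})/\fm_r(k).
\]
On pairs $(m,h)$, right translation by $m_0\in\sM_r(k)$ is $(mm_0,m_0^{-1}hm_0)$, right translation by $h_0\in\sH(k)$ is $(m,hh_0)$, and left translation by $l\in\sL_r(k)$ is $(lm,h)$. The claim follows from the K\"unneth formula by taking $\fm_r(k)$-invariants.
\end{proof}

\begin{cor}\label{cor:generic}
For every parabolic subgroup $P$ with Levi factor $M_{\bF}$, we have
\[
R\Gamma_c(\sY_{P,r},\IC)e_X\xrightarrow{\ \sim\ }R\Gamma(\sY_{P,r},\IC)e_X\cong\cInd_J^{G(F)_x}\bigl(\kappa\otimes\Lambda[\sM_r(k)]e_X\bigr).
\]
In particular, Theorem \ref{thmA} holds.
\end{cor}

\begin{proof}
Take $L=M$ in Theorem \ref{thm:reduction}. The variety for $M$ is the discrete set $\sM_r(k)$, and its cohomology is the regular bimodule. Since $e_X$ is central, only $\xi=\phi$ occurs. Apply Proposition \ref{prop:Heisenberg}. The resulting bimodule is projective over $\Lambda[\sM_r(k)]$, and its tensor product with $\rho\otimes\phi$ is $\Ind_{r,\phi}(\rho)$.
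\end{proof}

\section{Howe-factorizable characters}\label{sec:Howe}

In this section, we iterate Theorem \ref{thm:reduction}. This requires a comparison of different levels, which is the only place where convexity enters.

\subsection{Fibers of the change of level}

Let $t>0$ be a real number and $A=\fg_t$. We write $t-$ for the preceding jump of the filtration, and $A^*_\alpha$ for the weight spaces of the dual of $A$.

\begin{lem}\label{lem:fiber}
Let $h\in\sX_{Q,t}$, $\eta\in A^*(k)$ and $\xi={}^h\eta$, so that $\sigma(\xi)={}^{\La(h)}\xi$. The fiber of $\sX_{Q,t}\to\sX_{Q,t-}$ through $h$ is
\[
\{ha\mid a\in A,\ \sigma(a)-a\in h^{-1}(A\cap\sU)h\}.
\]
The $\psi\circ\eta$-part of its compactly supported cohomology, for the right action of $A(k)$ on the fiber, vanishes unless $\xi(A\cap\sU)=0$. In that case it has rank one and is generated by the top class times the locally constant function $\psi(\eta(a))$. Moreover, $\xi(z)\in k$ for $z\in\fl_t(k)$, and $z$ acts by $\psi(\xi(z))$.
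\end{lem}

\begin{proof}
The description of the fiber follows from $\La(ha)=\La(h)\cdot h\La(a)h^{-1}$. It is the Lang covering of the vector space $h^{-1}(A\cap\sU)h$, so the part in question is the cohomology of $\cL_\psi(\pm\eta)$ on this space. It vanishes unless $\eta$ is zero there. If it is, then $\eta(a)\in k$ on the fiber, and $\psi(\eta(a))$ trivializes the sheaf. Finally, left multiplication by $z$ replaces $a$ by $h^{-1}zh+a$.
\end{proof}

Takaya reduces his theorem for general $P$ to a vanishing statement for these fibers \cite[Question 6.18]{Tak26}. We do not need it, but the lemma proves it for the forms that arise from generic characters.

\begin{prop}
Let $L=M$ and $t=r$, and let $X$ be $(G,M)$-generic. Suppose that the character $\psi\circ X$ of $\fm_r(k)$ occurs in the cohomology of the fiber through $h$. Then the image $u\in\sU_0$ of $\La(h)$ equals $\sigma(v)v^{-1}$ for some $v\in\sU_0\cap\sigma^{-1}(\sU_0)$.
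\end{prop}

\begin{proof}
Extend $X$ to $A$ by zero on the root spaces. Let $U'$ be one of $\sU_0$, $\sigma(\sU_0)$ and their intersection. By genericity and induction on the height of roots, $v\mapsto{}^vX$ is a bijection from $U'$ onto $X+\bigoplus A^*_\alpha$, the sum being over the roots of $U'$. Lemma \ref{lem:fiber} gives an element $\xi$ of this affine space for $\sU_0$ with $\sigma(\xi)={}^u\xi$. Write $\xi={}^vX$. Then ${}^{\sigma(v)}X={}^{uv}X$ lies in the affine spaces of both $\sU_0$ and $\sigma(\sU_0)$, hence in that of their intersection. By injectivity, $\sigma(v)=uv\in\sU_0\cap\sigma(\sU_0)$.
\end{proof}

\subsection{Twisting and lowering the level}

From now on, $L=T$ and $Q=B$ is a Borel subgroup. For a character $\theta$ of $T(F)$ trivial on $T(F)_{x,r+}$, put
\[
\cR^G_{B,r}(\theta)=R\Gamma_c(\sY^G_{B,r},\IC)\otimes_{\sT_r(k)}\theta.
\]
For a twisted Levi subgroup $M\supset T$, we abbreviate $B\cap M$ to $B$ in this notation. Lemmas \ref{lem:twist} and \ref{lem:level}(1) are derived versions of \cite[Proposition 3.7 and Lemma 3.5]{Cha24}.

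\begin{lem}\label{lem:twist}
Let $\phi$ be a character of $G(F)$ that is trivial on $G(F)_{x,r+}$ and on the image of $G_{\mathrm{sc}}(F)$. Then $\cR^G_{B,r}(\theta\phi)\cong\cR^G_{B,r}(\theta)\otimes\phi$.
\end{lem}

\begin{proof}
Let $\iota\colon\sG'\to\sG_r$ be the map from the connected group attached to $G_{\mathrm{sc}}$. The group $\sU$ lifts canonically to $\sG'$. By Lang's theorem, each $h\in\sX_{B,r}$ can be written as $\iota(h')g$ with $\La(h')\in\sU$ and $g\in\sG_r(k)$, and $g$ is unique modulo $\iota(\sG'(k))$. So $f(h)=\phi(g)$ is a locally constant function that descends to $\sY_{B,r}$. It satisfies $f(thg')=\phi(t)f(h)\phi(g')$ for $t\in\sT_r(k)$ and $g'\in\sG_r(k)$. Multiplication by $f$ gives the isomorphism.
\end{proof}

Suppose that $T$ is elliptic, so that every Frobenius orbit of roots has sum zero. For a positive root $\alpha$, let $n(\alpha)$ be the least $i\geq1$ such that $\sigma^{-i}(\alpha)$ is negative. Following \cite{IN25}, $B$ is \emph{convex} if
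\begin{equation}\label{eq:convex}
n(\alpha+\beta)\leq\max(n(\alpha),n(\beta))
\end{equation}
for all positive roots $\alpha,\beta$ whose sum is a root, and if the same holds with $\sigma$ in place of $\sigma^{-1}$. We use only \eqref{eq:convex}. It implies the same bound for every root $i\alpha+j\beta$ with $i,j\geq1$ \cite[Lemma 3.2]{IN25}, and it is inherited by twisted Levi subgroups containing $T$.

\begin{lem}\label{lem:level}
Let $0\leq s\leq r$, and let $\theta$ be trivial on $T(F)_{x,s+}$.
\begin{enumerate}
\item The $G(F)_{x,s+}$-invariants of $\cR^G_{B,r}(\theta)$ form a direct summand isomorphic to the complex $\cR^G_{B,s}(\theta)[\dim\sY_{B,s}-\dim\sY_{B,r}]$.
\item If $T$ is elliptic and $B$ is convex, this summand is the whole complex.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient of $\sX_{B,r}$ by the $p$-group $G(F)_{x,s+}/G(F)_{x,r+}$ is $\sX_{B,s}\times_{\sU_s}\sU_r$, an affine space bundle over $\sX_{B,s}$. The maps $\sX\to\sY$ are also affine space bundles. As $R\Gamma_c(-,\Lambda)[2\dim]$ is invariant under such bundles, (1) follows.

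For (2), by (1) and induction on the jumps, it suffices to show that $\fg_t(k)$ acts trivially on $\cR^G_{B,t}(\theta)$ for $s<t\leq r$. Suppose that $\psi\circ\eta$ occurs. By Lemma \ref{lem:fiber}, there is $h\in\sX_{B,t}$ such that $\xi={}^h\eta$ vanishes on $A\cap\sU$ and on $\ft_t$. Thus all weights of $\xi$ are positive roots. Put $u=\La(h)$.

We first move $u$ into the Steinberg cross-section, as in \cite{IN25}. The root groups with $n\leq i$ span a subgroup $\sU^{(i)}\subset\sU$. If $u\in\sU^{(i)}$ with $i\geq2$, write $u=\sigma(v)u_1$, where $u_1\in\sU^{(1)}$ and $\sigma(v)$ is a product of root elements with $2\leq n\leq i$. Then $v\in\sU^{(i-1)}$ and $\La(v^{-1}h)=u_1v\in\sU^{(i-1)}$. Replacing $h$ by $v^{-1}h$ keeps the weights of $\xi$ positive. So we may assume $u\in\sU^{(1)}$.

Suppose $\xi\neq0$, and let $m$ be the maximum of $n$ on its weights. By \eqref{eq:convex}, the weights of ${}^u\xi$ are positive and satisfy $n\leq m$. But ${}^u\xi=\sigma(\xi)$, and $n(\sigma(\beta))=n(\beta)+1$ whenever $\beta$ and $\sigma(\beta)$ are positive. This is a contradiction, so $\eta=0$.
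\end{proof}

\subsection{Successive inductions}

\begin{sett}\label{sett:Howe}
Let $G=G_1\supset G_2\supset\dots\supset G_{n+1}\supset T$ be twisted Levi subgroups, and let $r_1>\dots>r_n>r_{n+1}=0$ be integers. Let $\phi_i$ be a $(G_i,G_{i+1})$-generic character of $G_{i+1}(F)$ of depth $r_i$, trivial on the image of $G_{i+1,\mathrm{sc}}(F)$. Let $\theta_0$ be a character of $T(F)$ of depth zero, and put $\theta=\theta_0\prod_i\phi_i|_{T(F)}$.
\end{sett}

\begin{thm}\label{thm:Howe}
Let $B$ be any Borel subgroup containing $T_{\bF}$, and put $\delta=\sum_{i=1}^n\delta_i$, where $\delta_i=\dim\sY^{G_{i+1}}_{B,r_i}-\dim\sY^{G_{i+1}}_{B,r_{i+1}}$. Then
\[
\Ind_{r_1,\phi_1}\circ\dots\circ\Ind_{r_n,\phi_n}\bigl(\cR^{G_{n+1}}_{B,0}(\theta_0)\bigr)[-\delta]
\]
is a direct summand of $\cR^G_{B,r_1}(\theta)$. It is the whole complex if $T$ is elliptic in $G_2$ and $B\cap G_2$ is convex.
\end{thm}

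\begin{proof}
Put $\theta'=\theta\phi_1^{-1}$, which is trivial on $T(F)_{x,r_2+}$. Theorem \ref{thm:reduction} for $M=G_2$ and Lemma \ref{lem:twist} give
\begin{equation}\label{eq:step}
\cR^G_{B,r_1}(\theta)\cong\cInd_J^{G(F)_x}\bigoplus_\xi R\Gamma_c(\sY^{\sH},\IC)_\xi\otimes\bigl(\cR^{G_2}_{B,r_1}(\theta')\otimes\phi_1\bigr)_\xi.
\end{equation}
The term $\xi=\phi_1$ is $\Ind_{r_1,\phi_1}$ of the $G_2(F)_{x,r_1}$-invariants of $\cR^{G_2}_{B,r_1}(\theta')$. By Lemma \ref{lem:level}(1), these invariants have $\cR^{G_2}_{B,r_2}(\theta')[-\delta_1]$ as a direct summand. Under the additional hypotheses, Lemma \ref{lem:level}(2) shows that this summand is all of $\cR^{G_2}_{B,r_1}(\theta')$, so no other term occurs. These hypotheses pass to $G_3$, and we conclude by induction on $n$.
\end{proof}

\section{A regular character with cohomology in two degrees}\label{sec:example}

In this section, we prove Theorem \ref{thmD}. Let $\Lambda=\Qla$ and $F=k(\!(\pi)\!)$. Let $k'/k$ have degree $8$, put $\bq=q^8$ and $F'=k'(\!(\pi)\!)$, and let $\Fr$ be the $\bq$-power Frobenius. We take
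\[
M=\Res_{F'/F}\GL_6\subset G=\GL_{48},
\]
with $x$ the standard hyperspecial point.

\subsection{Flags stable under a nilpotent element}

Let $s_1,\dots,s_5\in S_6$ be the simple reflections, and put $u=s_2s_4$ and $v=s_1s_3s_5$. The element
\[
(w_1,\dots,w_8)=(u,s_3,s_3,u,s_3,s_3,u,v)
\]
of the Weyl group $S_6^8$ determines a maximal torus of $\Res_{k'/k}\GL_6$ and a Borel subgroup over $\bar k$ containing it \cite[Section 1]{DL76}. Let $T\subset M$ be the base change of this torus. Let $B$ be any Borel subgroup of $G_{\bF}$ that meets $M$ in the base change of this Borel subgroup. The product $w_1\cdots w_8=uv$ is a $6$-cycle, so $T(F)$ is the multiplicative group of the unramified extension of degree $48$. The groups $M(F)_x$ and $T(F)$ are products of their parahoric subgroups with $\pi^{\mathbb{Z}}$, and we omit this factor.

A \emph{framing} of a full flag $\cF$ in $\bar k^6$ is a basis vector of each graded piece. If $\cF$ and $\cF'$ are in relative position $s_j$, framings are transported by the natural isomorphisms
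\[
\cF_j/\cF_{j-1}\xrightarrow{\sim}\cF_{j+1}/\cF'_j,\qquad\cF_{j+1}/\cF_j\xleftarrow{\sim}\cF'_j/\cF_{j-1}.
\]
The same applies to products of commuting reflections. The variety $\sY^M_{B,0}$ classifies sequences of framed flags $\cF^0,\dots,\cF^8=\Fr(\cF^0)$ such that $(\cF^{i-1},\cF^i)$ is in relative position $w_i$, compatibly with the framings.

Let $\epsilon_1,\dots,\epsilon_6$ be the standard basis. Define $\eta\in\mathfrak{gl}_6(k')$ by $\eta\epsilon_1=\eta\epsilon_2=0$ and $\eta\epsilon_{j+2}=\epsilon_j$. Let $\sY_\eta\subset\sY^M_{B,0}$ be the locus where all the flags are $\eta$-stable, and put $\Omega=\bA^1\setminus k'$.

\begin{lem}\label{lem:Yeta}
There is an invertible function $g$ on $\Omega$ such that
\[
\sY_\eta\cong\bigl\{(c,a,z)\in\Omega\times\Gm\times\Gm\bigm|z^{\bq^6-1}=a^{\bq(\bq+1)(\bq^3-1)}g(c)\bigr\}\times\bA^3,
\]
with $\sT_0(k)\cong\mathbb{F}_{\bq^6}^\times$ acting by scaling $z$.
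\end{lem}

\begin{proof}
Suppose that two $\eta$-stable flags differ at $j$ and agree at $j\pm1$. Then $\eta\cF_{j+1}\subset\cF_j\cap\cF'_j=\cF_{j-1}$. As $\Ker\eta$ has dimension $2$, this means $\cF_{j+1}=\eta^{-1}\cF_{j-1}$. So the three kinds of steps give the following conditions:
\begin{align*}
&\cF_2^i=\Ker\eta,\quad\cF_4^i=\Ker\eta^2&&(i=0,7),\\
&\cF_3^i=\eta^{-1}\cF_1^i,\quad\cF_5^i=\eta^{-1}\cF_3^i&&(i=0,1,3,4,6,7),\\
&\cF_4^i=\eta^{-1}\cF_2^i&&(1\leq i\leq6).
\end{align*}
The line $l=\cF^i_1$ is the same for $0\leq i\leq7$. Hence $\cF^7=\cF^0$, $\cF^3=\cF^1$ and $\cF^6=\cF^4$. The flags $\cF^0,\cF^1,\cF^4$ are determined by $l$ and by the lines $y_0,y_1,y_2$ that their second terms define in the plane $\eta^{-1}l/l$. These three lines are distinct, $y_0=\Ker\eta/l$, and $l\neq\Fr(l)$. Conversely, any such lines occur, and each of $\cF^2$ and $\cF^5$ then varies freely in an affine line.

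Write $l=\langle\epsilon_1+c\epsilon_2\rangle$ with $c\in\Omega$, and put $b_{2i-1}=\epsilon_{2i-1}+c\epsilon_{2i}$ and $b_{2i}=\epsilon_{2i}$. This basis is adapted to $\cF^0$. We have $y_0=\langle b_2\rangle$ and $y_i=\langle b_3+a_ib_2\rangle$ for $i=1,2$, with $a=a_2-a_1\neq0$. So the unframed sequences form the variety $\Omega\times\Gm\times\bA^3$.

Now we transport the framing $(b_j)$. Two $s_3$-steps that return to the same flag act trivially. Along $y_0\to y_1\to y_2\to y_0$, we have
\[
b_2\mapsto b_2\mapsto a^{-1}(b_3+a_2b_2)\mapsto a^{-1}b_3,\qquad b_3\mapsto b_3+a_1b_2\mapsto-ab_2\mapsto-ab_2.
\]
The same formulas hold for $(b_4,b_5)$, while $b_1$ and $b_6$ are fixed. Put $b'_j=\Fr(b_j)$ and $\Delta=c^{\bq}-c$. The last step sends $b_{2i-1}$ to $-\Delta b'_{2i}$ and $b_{2i}$ to $\Delta^{-1}b'_{2i-1}$. A framing $(z_jb_j)$ must be carried to $(z_j^{\bq}b'_j)$, which means
\begin{align*}
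z_1^{\bq}&=-a\Delta^{-1}z_3,&z_3^{\bq}&=-a\Delta^{-1}z_5,&z_5^{\bq}&=\Delta^{-1}z_6,\\
z_6^{\bq}&=-a^{-1}\Delta z_4,&z_4^{\bq}&=-a^{-1}\Delta z_2,&z_2^{\bq}&=-\Delta z_1.
\end{align*}
Eliminate $z_3,z_5,z_6,z_4,z_2$ in this order. The result is $z_1^{\bq^6-1}=\pm a^{\bq^4+\bq^5-\bq-\bq^2}\Delta^m$ for an integer $m$, which is the stated equation.
\end{proof}

\subsection{The character}

Let $\theta_0$ be a depth zero character of $T(F)$, trivial on $\pi$, of order $(\bq+1)(\bq^3-1)$. This number divides $\bq^6-1$. Let $\beta$ generate $k'$ over $k$. Choose a character $\chi$ of $F'^\times$ of depth $1$ with $\chi(1+\pi y)=\psi(\mathrm{Tr}_{k'/k}(\beta y))$ for $y\in k'$. The conjugates of $\beta$ are distinct, so $\phi=\chi\circ\det$ is $(G,M)$-generic of depth $1$. Put $\theta=\theta_0\phi|_{T(F)}$.

\begin{thm}\label{thm:example}
The character $\theta$ is regular: its restriction to $T(F)_{x,0}$ has trivial stabilizer in the rational Weyl group. The complement $\cE\subset\cR^G_{B,1}(\theta)$ of the summand in Theorem \ref{thm:Howe} has nonzero cohomology in two consecutive degrees.
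\end{thm}

\begin{proof}
The rational Weyl group is the Galois group of the extension of degree $48$. An element that fixes $\theta$ on the units fixes $\beta$. It therefore fixes $\phi|_{T(F)}$, and hence $\theta_0$. The order of $\theta_0$ exceeds $\bq^j-1$ for $j\leq3$, so this element is trivial.

Since $x$ is hyperspecial and $r=1$, the set $R$ is empty. So $\sY^{\sH}=\fm_1(k)$, and the first factor of every term in \eqref{eq:step} is one-dimensional, in degree $0$. Regard $\eta$ as an element of $\fm_1^*(k)$ through the trace form. It suffices to show that the $\psi\circ\eta$-part of $\cR^M_{B,1}(\theta_0)$ is nonzero in two consecutive degrees, since it contributes to a term with $\xi\neq\phi$.

We have $\sM_1=\sM_0\ltimes\fm_1$, so $\sX^M_{B,1}\to\sX^M_{B,0}$ has a section, equivariant under $\sT_0(k)$. Apply Lemma \ref{lem:fiber} along this section. The $\psi\circ\eta$-part of the direct image is supported on the preimage of $\sY_\eta$. There it is a shifted constant sheaf, trivialized by a $\sT_0(k)$-invariant function. The group $\ft_1(k)$ acts trivially on it, because $\eta$ is nilpotent. Up to a shift, the part in question is therefore $R\Gamma_c(\sY_\eta,\Qla)\otimes_{\sT_0(k)}\theta_0$.

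By Lemma \ref{lem:Yeta}, this is the cohomology of an external product of Kummer sheaves on $\Omega\times\Gm\times\bA^3$. The sheaf on $\Gm$ is attached to $\theta_0^{\pm\bq(\bq+1)(\bq^3-1)}=1$, so it is constant. We obtain
\[
R\Gamma_c(\Omega,\mathcal{K})\otimes R\Gamma_c(\Gm,\Qla)[-6],
\]
where $\mathcal{K}$ is tame of rank one. The first factor has Euler characteristic $1-\bq\neq0$, and the second is nonzero in degrees $1$ and $2$.
\end{proof}

\end{document}
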